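\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\Nod}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\RE}{Re}

\begin{document}
\title{Dimension breaking for static black strings:\\ non-uniform solutions up to pinching of the horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study static solutions of the vacuum Einstein equations with one compact spatial dimension. Formal expansions and numerical computations have long indicated that non-uniform black strings bifurcate from the uniform string at the threshold of the Gregory--Laflamme instability, and that their branch continues until the horizon pinches. We prove both statements in every spacetime dimension greater than four. The bifurcation is caused by a simple transverse eigenvalue, which we find by differentiating the family of uniform strings. The continuation relies on two maximum principles, for the argument and the modulus of a quotient of two gradients. They imply that compactness can be lost only if the ratio of the smallest to the largest radius of the horizon tends to zero. In particular, every ratio in $(0,1)$ is attained by a smooth black string.
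\end{abstract}

\section{Introduction}

We consider static solutions of the vacuum Einstein equations $\Ric=0$ in $n+3\ge5$ spacetime dimensions, of the form
\begin{equation}\label{metric}
-N^2dt^2+e^{2b}(dx^2+dy^2)+R^2g_{S^n},\qquad x>0,\quad y\in\R/L\mathbb Z .
\end{equation}
Here $g_{S^n}$ is the unit round metric and $N,R,b$ depend on $(x,y)$. We call such a solution a \emph{black string} with period $L$ and surface gravity $\kappa>0$ if the following conditions hold.
\begin{enumerate}
\item[(B1)] The functions $N/x>0$, $R>0$ and $b$ extend smoothly to $\R^2$ as even functions of $x$ and of $y$, and $e^{-b}N_x=\kappa$ on $x=0$.
\item[(B2)] For some function $r(x)$, the quantities $N-1$, $b$, $R/r-1$ and $r'-1$ are $O(x^{1-n})$ as $x\to\infty$, and their derivatives of order $j$ are $O(x^{1-n-j})$.
\end{enumerate}
By (B1), the set $x=0$ is a nondegenerate horizon with cross-section $S^n\times S^1$. By (B2), the metric is asymptotic to the product of Minkowski space and a circle of length $L$. Replacing $-N^2dt^2$ by $N^2dt^2$, with $t$ of period $2\pi/\kappa$, gives a smooth complete Ricci-flat Riemannian metric $g$ on $\R^2\times S^n\times S^1$. We fix the length scale by taking $\kappa=(n-1)/2$.

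For every $L$ there is a solution independent of $y$, the \emph{uniform} string, given by
\begin{equation}\label{uniform}
b=0,\qquad N_0=R_0'=\sqrt{1-R_0^{1-n}},\qquad R_0(0)=1 .
\end{equation}
It is the product of the Schwarzschild--Tangherlini metric and a circle. We are interested in solutions which break this translation invariance. Their non-uniformity is measured by the ratio of
\[
r_-=\min_yR(0,y)\quad\text{and}\quad r_+=\max_yR(0,y).
\]

Gregory and Laflamme \cite{GL} discovered that long uniform strings are unstable. At the threshold there is a static linear mode, which corresponds to the negative mode of the Riemannian Schwarzschild metric \cite{GPY,Reall}. Horowitz and Maeda \cite{HM} conjectured that non-uniform strings exist. Gubser \cite{Gubser} computed the first terms of a formal expansion from the threshold, and Wiseman \cite{Wiseman} followed the branch numerically to small values of $r_-/r_+$. Later computations and expansions for large $n$ can be found in \cite{Sorkin,KA,Emparan}. Kol \cite{Kol} conjectured that the branch ends when the horizon pinches, at a conical singularity where it meets a branch of black holes with spherical horizon.

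The closest rigorous results known to us concern the linearized equations. Hollands and Wald \cite{HW} showed that thermodynamic instability produces long-wave perturbations with negative canonical energy, and Collingbourne \cite{Coll} constructed growing modes in five dimensions. We know of no earlier existence proof for non-uniform strings, even near the threshold, although we have not been able to survey the most recent literature on this point.

Our starting point is the method used by Haragus, Truong and Wahl\'en \cite{HTW} for periodic water waves; see also \cite{GHS}. There, the simple transverse eigenvalue responsible for instability also induces a dimension-breaking bifurcation, and it is located by comparing the linearized problem with the derivative of the family of lower-dimensional solutions. Here this derivative is explicit and has exactly one zero, which gives the eigenvalue for all $n$. The Lyapunov center theorem used in \cite{HTW} does not apply, because the continuous spectrum reaches the origin. We therefore reduce the Einstein equations to a compact fixed-point problem.

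The main part of the work is the passage to large amplitude. We introduce two functions $\tau$ and $\theta$, modelled on the Levi-Civita variables for water waves, and show that their signs are preserved along the branch. The use of such a nodal property is borrowed from the global theory of Stokes waves \cite{KN}. The sign of $\tau$ controls the geometry, and the sign of $\theta$ controls the period.

Our results are collected in the next theorem. The topology is that of Section~\ref{s:fixed}.

\begin{thm}\label{main}
Fix $n\ge2$. There exist $k_*>0$ and a connected set $\mathcal C$ of black strings with surface gravity $\kappa=(n-1)/2$ which contains the uniform string of period $2\pi/k_*$ and has the following properties.
\begin{enumerate}[(i)]
\item (Dimension-breaking bifurcation) Near this uniform string, $\mathcal C$ is a smooth curve parametrized by $\eps\in[0,\eps_0)$, with
\[
L=2\pi/k_*+O(\eps^2),\qquad R(0,y)=1-\eps\cos(2\pi y/L)+O(\eps^2).
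\]
\item (Monotonicity) Every other element of $\mathcal C$ satisfies $R_y(0,y)>0$ for $0<y<L/2$.
\item (Compactness) For each $\delta>0$, the subset of $\mathcal C$ on which $r_-\ge\delta r_+$ is compact.
\item (Pinching) The ratio $r_-/r_+$ takes every value in $(0,1)$ on $\mathcal C$, and $\kappa r_+\le en$. In particular, $\inf_{\mathcal C}r_-=0$.
\end{enumerate}
\end{thm}

At the point $(0,0)$, planes tangent to $S^n$ have sectional curvature $r_-^{-2}$, so the curvature is unbounded along $\mathcal C$. The theorem also shows that a static vacuum black hole with these asymptotics is not determined by $L$, $\kappa$ and the topology of its horizon. Part (iv) establishes the pinching in Kol's picture. We do not prove that $L$ stays bounded as $r_-\to0$, that the limit is conical, or that it is also a limit of spherical black holes.

In Section~\ref{s:prelim} we derive the fixed-point formulation, and in Section~\ref{s:linear} we study its linearization. The nodal properties and the a priori estimates are proved in Sections~\ref{s:nodal} and~\ref{s:apriori}, and Theorem~\ref{main} in Section~\ref{s:bif}. Appendix~\ref{a:tools} states the general results that we quote. Appendices~\ref{a:map} and~\ref{a:angle} contain two computations.

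\section{Preliminaries}\label{s:prelim}

In this section we eliminate $b$, choose function spaces, and collect properties shared by all solutions.

\subsection{Reduction of the Einstein equations}

We identify plane vectors with complex numbers, so that $\nabla=\partial_x+i\partial_y$ and $\bar vw=v\cdot w+i\,v\wedge w$. Products and quotients written without a dot or wedge are complex. The symbols $\Delta$ and $|\cdot|$ refer to the flat metric unless they carry the subscript $g$. Set
\[
a=\log N,\quad c=\log R,\quad W=NR^n,\quad \sigma=\log W,\quad \rho=W^{1/n},\quad q=\frac{n+1}n .
\]
For functions of $(x,y)$ we have $\Delta_g=e^{-2b}(\Delta+\nabla\sigma\cdot\nabla)$. The components of $\Ric=0$ along $\partial_t$ and along $S^n$, and its trace-free part in the $(x,y)$-plane, are
\begin{equation}\label{einstein}
\Delta_ga=0,\qquad \Delta_gc=(n-1)R^{-2},\qquad \nabla\nabla\sigma+(\nabla a)^2+n(\nabla c)^2=2\nabla b\,\nabla\sigma .
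\end{equation}
If these hold, then $\Ric=f\,e^{2b}(dx^2+dy^2)$ for some function $f$, and the contracted Bianchi identity reads $f\nabla\sigma=0$. Thus \eqref{einstein} is equivalent to $\Ric=0$ when $\nabla W\neq0$, which we assume from now on.

We introduce
\begin{equation}\label{HB}
H=R^2e^{-2b}|\nabla W|^2,\qquad B=\frac{n(n-1)W^2}{H},\qquad E=\frac{(\nabla a)^2}{\nabla\sigma}.
\end{equation}
The function $H$ is a variant of the mass function familiar from spherically symmetric gravity. The first two equations in \eqref{einstein} are equivalent to
\begin{equation}\label{system}
\Delta a+\nabla\sigma\cdot\nabla a=0,\qquad \Delta\sigma+(1-B)|\nabla\sigma|^2=0 .
\end{equation}
Given \eqref{system}, differentiation of \eqref{HB} yields
\[
\nabla\log H=2\nabla c+(B+1)\nabla\sigma+\nabla\nabla\sigma/\nabla\sigma-2\nabla b .
\]
Since $nc=\sigma-a$, the third equation in \eqref{einstein} and the condition on the surface gravity become
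\begin{equation}\label{Heq}
\nabla H=AH+n(n-1)W\nabla W,\qquad H|_{x=0}=\kappa^2R^{2n+2},
\end{equation}
where
\[
A=q(\nabla\sigma-E)=(n+1)\nabla c\,\bigl(2-nW\nabla c/\nabla W\bigr).
\]
The last expression is regular at $x=0$. It is enough to impose one component of \eqref{Heq}.

\begin{lem}\label{l:constraint}
Let $N/x$ and $R$ be smooth, positive and even in $x$, with $\nabla W\ne0$. Define $H$ by the $x$-component of \eqref{Heq} and its initial condition. If $H>0$ and \eqref{system} holds, then \eqref{Heq} holds. Hence, with $b$ defined by \eqref{HB}, the metric \eqref{metric} is Ricci-flat and has surface gravity $\kappa$.
\end{lem}

\begin{proof}
Let $z=\nabla a/\nabla\sigma$. By \eqref{system}, $\Delta a=-|\nabla\sigma|^2\RE z$, and therefore
\[
\curl E=\IM\bigl(2z\Delta a-z^2\Delta\sigma\bigr)=-B|\nabla\sigma|^2\IM z^2=-B\,\nabla\sigma\wedge E .
\]
This says that $H\curl A+n(n-1)W\nabla W\wedge A=0$. Write $\nabla H-AH-n(n-1)W\nabla W=(0,\zeta)$. Taking the curl gives $\zeta_x=(\RE A)\zeta$. On $x=0$ we have $\IM A=2(n+1)c_y$, so $\zeta=0$ there. Hence $\zeta\equiv0$.
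\end{proof}

For large $x$ it is convenient to use $Y=H/(nW)^2=(n-1)/(nB)$. Equations \eqref{system} and \eqref{Heq} give
\begin{gather}
\nabla\log B=(2-q-B)\nabla\sigma+qE,\label{Beq}\\
\nabla\bigl(\rho^{n-1}(Y-1)\bigr)=-q\rho^{n-1}YE,\qquad
\Delta\rho=(n-1)\Bigl(\frac1Y-1\Bigr)\frac{|\nabla\rho|^2}{\rho}.\label{Yeq}
\end{gather}

\subsection{Fixed-point formulation}\label{s:fixed}

Let $k=2\pi/L$ and write
\[
a=a_0+u,\qquad \sigma=\sigma_0+\nu,\qquad U=(u,\nu),
\]
where the subscript $0$ refers to \eqref{uniform}. With
\[
\|f\|_\gamma=\sup_{m\ge0}\,(1+m)^\gamma\|f\|_{C^{1/2}([m-1,m+1]\times\R)},
\]
let $\X,\Y,\Z$ be the spaces of functions which are even in $x$, even and periodic in $y$, and have finite norms
\[
\|f\|_\X=\|f\|_{1/4}+\|\partial f\|_{5/4},\qquad \|f\|_\Y=\|f\|_{5/2},\qquad
\|f\|_\Z=\sum_{j=0}^2\|\partial^jf\|_{j+1/2}.
\]
The embedding $\Z\subset\X$ is compact. We make the spaces independent of $k$ by rescaling the period to $2\pi$, but $\nabla$ and $\Delta$ always refer to the unscaled variable $y$.

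For $U\in\X^2$ with $\nabla W\ne0$, define $H$ as in Lemma~\ref{l:constraint}. Let $\OO_j$ be the set of $(k,U)$ such that
\[
j^{-1}\le k\le j,\qquad \|U\|_{\X^2}\le j,\qquad |x\nabla\sigma|\ge j^{-1},\qquad H\ge j^{-1}(1+x)^{2n}\quad(x\ge0),
\]
and let $\OO=\bigcup_j\OO_j$. The system \eqref{system} reads $T_kU=G(k,U)$, where
\[
T_kU=\begin{pmatrix}\Delta u+\sigma_0'u_x+a_0'\nu_x\\ \Delta\nu+2\nu_x/x\end{pmatrix},\qquad
G=\begin{pmatrix}-\nabla u\cdot\nabla\nu\\ 2\nu_x/x+(1-B_0)\sigma_0'^2-(1-B)|\nabla\sigma|^2\end{pmatrix}.
\]
The next lemma is proved in Appendix~\ref{a:map}.

\begin{lem}\label{l:map}
The set $\OO$ is open in $(0,\infty)\times\X^2$, and $Y=1+O(x^{-1/2})$ as $x\to\infty$, uniformly on each $\OO_j$. The operator $T_k:\Z^2\to\Y^2$ is an isomorphism. The map $G:\OO\to\Y^2$ is smooth and is bounded on each $\OO_j$.
\end{lem}

Consequently $\K(k,U)=T_k^{-1}G(k,U)$ is a smooth map $\OO\to\X^2$ which is compact on each $\OO_j$, and $\K(k,0)=0$. By a \emph{solution} we mean a point of $\OO$ with $U=\K(k,U)$.

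We shall often regard $\Delta+(m/x)\partial_x$ as the Laplacian on $\R^{m+1}\times\R$, acting on functions which are radial in the first factor. The horizon then consists of interior points. Since $H$ is as regular as $\nabla U$, Schauder estimates, applied first to $\nu$ and then to $u$, show inductively that solutions are smooth. They also show that convergence of solutions in $\OO$ implies convergence in $C^\infty_{\rm loc}$.

\subsection{Properties of solutions}

\begin{lem}\label{l:basic}
Every solution is a black string and has the following properties.
\begin{enumerate}[(i)]
\item $N<1$, $|\nabla N|_g\le\kappa$, $|\nabla R|_g\le1$ and $\Delta_gR^{1-n}\le0$.
\item $x^n\nabla a\to(F,0)$ as $x\to\infty$ for some $F>0$, locally uniformly with respect to the solution. Moreover, $\nabla N$ has no zeros.
\item If $\nabla N\wedge\nabla R\equiv0$, then $U=0$.
\end{enumerate}
\end{lem}

\begin{proof}
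Lemma~\ref{l:constraint} gives $\Ric=0$ and (B1). Since $U\in\X^2$ and $Y\to1$, we have $N\to1$, $R/x\to1$, $b\to0$, $|\nabla N|_g\to0$ and $|\nabla R|_g\to1$ as $x\to\infty$. In particular, $g$ is complete.

(i) The maximum principle for $a$ gives $N<1$. On a slice $t=\text{const}$, the function $N$ is harmonic and the Ricci tensor is $N^{-1}\operatorname{Hess}N$. By Bochner's formula, the Laplacian of $|\nabla N|_g^2$ on the slice is at least $N^{-1}\langle\nabla N,\nabla|\nabla N|_g^2\rangle_g$. This gives the classical bound $|\nabla N|_g\le\kappa$.

Next let $Q=|\nabla R|_g^2$. We have $\Delta_gR=(n-1+Q)/R$, and the Hessian of $R$ has the eigenvalue $Q/R$ in the $n$ directions tangent to the sphere. Bochner's formula gives
\[
\tfrac12\Delta_gQ-R^{-1}\langle\nabla R,\nabla Q\rangle_g\ge(n-1)R^{-2}Q(Q-1).
\]
Thus $Q$ has no maximum larger than $1$, and $Q\le1$. Finally, $\Delta_gR^{1-n}=(n-1)^2R^{-1-n}(Q-1)\le0$.

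(ii) Comparison on $x\ge1$ gives $0<-a\le CR^{1-n}$. We apply interior estimates to the first equation in \eqref{system} on discs of radius $x/2$ in the half-plane. They show that $\nabla a=O(x^{-n})$, with $C^{1/2}$-seminorm $O(x^{-n-1/2})$. The oscillation of $\nabla a$ over a period is therefore $O(x^{-n-1/2})$. The mean of $a_y$ is zero. The mean $F$ of $Wa_x=R^nN_x$ is independent of $x$, and it is positive at $x=0$. This proves the limit.

Since $\Delta N=-n\nabla c\cdot\nabla N$, the zeros of $N_x-iN_y$ are isolated and have positive index, by Theorem~\ref{t:tools}(iii). As $N_x>0$ for $x=0$ and for large $x$, there are none.

(iii) The field $R^n\nabla N$ is bounded and divergence-free, and by assumption it is curl-free. Its $y$-component vanishes on $x=0$. By reflection and Liouville's theorem it is constant. Hence $N$ and $R$ depend only on $x$, and so do $H$ and $b$. The equation $\Ric(\partial_y,\partial_y)=0$ now reads $(Wb')'=0$, which gives $b=0$. By Birkhoff's theorem, the value of $\kappa$ and the condition $N\to1$, the solution is \eqref{uniform}.

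It remains to check (B2). We have $E=O(x^{1-2n})$, so \eqref{Yeq} gives $Y-1=O(x^{1-n})$ and $\Delta\rho=O(x^{-n})$. Iterating interior estimates for $a$ and $\rho$ on discs of radius $x/2$, and using \eqref{Yeq} for $Y$, we find
\[
\partial^ja,\ \partial^j(Y-1)=O(x^{1-n-j}),\qquad \partial^j\rho=O(x^{1-j}).
\]
Let $r(x)$ be the mean of $\rho$ over a period. By Poincar\'e's inequality in $y$, the difference $\rho-r$ and its derivatives decay faster than any power of $x$. Also $r'\to1$, and $r''$ is the mean of $\Delta\rho$. Condition (B2) now follows from $R=\rho N^{-1/n}$ and $e^{2b}=N^{-2/n}|\nabla\rho|^2/Y$.
\end{proof}

The proof of (iii) does not use periodicity. It applies to any smooth solution of \eqref{system}--\eqref{Heq} on the half-plane, regular at $x=0$, for which $R^n\nabla N$ is bounded, $N\to1$ and $b\to0$.

\section{Analysis of the linear operator}\label{s:linear}

We denote by $\mathcal L_k=T_k-d_UG(k,0)$ the linearization of \eqref{system} at the uniform string.

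\subsection{Reduction to a scalar operator}

In this section we write $S=\sigma_0'$, $P=a_0'$, $z=P/S$ and $B=B_0$. Then $W_0P=\kappa$ and
\begin{equation}\label{ode}
S'=(B-1)S^2,\quad P'=-SP,\quad z'=-BSz,\quad B'=BS(2-q-B+qz^2).
\end{equation}
From \eqref{uniform} we also find
\[
z=\frac{n-1}{2nR_0^{n-1}-n-1},\qquad V:=2qBP^2=\frac{2(n^2-1)z^2}{R_0^2}.
\]

Let $\beta$ be the variation of $\log B$. The $x$-component of \eqref{Beq} and the initial condition in \eqref{Heq} give
\[
\beta_x+BS\beta=(2-q-B-qz^2)\nu_x+2qzu_x,\qquad \beta=(2-2q)\nu+2qu\quad\text{on }x=0 .
\]
By \eqref{ode}, the solution is $\beta=(2-q-B-qz^2)\nu+2qzu$. With this $\beta$,
\[
\mathcal L_kU=\bigl(\Delta u+Su_x+P\nu_x,\ \ \Delta\nu-2(B-1)S\nu_x-BS^2\beta\bigr).
\]
Substitute $u=P\xi$ and $\nu=S(\xi+\chi)$. Using \eqref{ode} again, the equation $\mathcal L_kU=(h_1,h_2)$ becomes
\begin{equation}\label{xichi}
\Delta\xi+(S\chi)_x=h_1/P,\qquad \Delta(\xi+\chi)+V\chi=h_2/S .
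\end{equation}
We subtract these equations and set $f=\kappa\chi/W_0=z\nu-u$. The result is
\begin{equation}\label{master}
f_{yy}-\M f=zh_2-h_1,\qquad \M f:=-W_0^{-1}(W_0f_x)_x-Vf .
\end{equation}
This is the master operator of Kol and Sorkin \cite{KS}. With the regular boundary condition at $x=0$, it is self-adjoint in $L^2((0,\infty),W_0\,dx)$ and has essential spectrum $[0,\infty)$.

\subsection{Spectral properties}

\begin{thm}[Linear operator]\label{t:linear}
The operator $\M$ has exactly one negative eigenvalue $-k_*^2$. It is simple, with a positive, exponentially decaying eigenfunction $f_*$. The kernel of $I-d_U\K(k_*,0)$ is spanned by a vector $U_*=(u_*(x),\nu_*(x))\cos k_*y$ with $z\nu_*-u_*=f_*$, and
\[
\partial_kd_U\K(k_*,0)U_*\notin\operatorname{ran}\bigl(I-d_U\K(k_*,0)\bigr).
\]
\end{thm}

\begin{proof}
\textbf{The eigenvalue.} For $\lambda>0$, the functions $\lambda N_0(x/\lambda)$ and $\lambda R_0(x/\lambda)$ solve \eqref{system}--\eqref{Heq} with the same $\kappa$, although $N\to\lambda$ at infinity. Differentiation at $\lambda=1$ gives the solution $u=1-xP$, $\nu=n+1-xS$ of the linearized equations. Hence
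\[
f_0=(n+1)z-1\quad\text{satisfies}\quad\M f_0=0 .
\]
This function is regular at $x=0$ and decreases from $n$ to $-1$. It has exactly one zero, so the first two assertions follow from Sturm's oscillation theorem.

\textbf{The kernel.} We treat each Fourier mode $\cos\ell y$, with $\ell\in\{0,k_*,2k_*,\dots\}$, separately. For an element of the kernel, $f$ is regular at $0$, tends to zero at infinity, and solves $\M f=-\ell^2f$. The function $\xi$ is odd in $x$ and grows at most polynomially.

If $\ell=0$, then $f$ is a multiple of $f_0$, so $f=0$. By \eqref{xichi}, $\xi=Cx$. Then $\nu\to Cn$ at infinity, so $C=0$.

If $\ell>0$, then $f$ decays exponentially. Hence $f=0$, unless $\ell=k_*$ and $f$ is a multiple of $f_*$. Given $f$, the equation $\xi''-\ell^2\xi=-(S\chi)'$ has a unique odd solution of polynomial growth, and this solution decays exponentially. The kernel is therefore as stated.

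\textbf{Transversality.} On $\Z^2$ we have $I-d_U\K(k,0)=T_k^{-1}\mathcal L_k$. If the last assertion failed, there would be $U_1\in\Z^2$ with
\[
\mathcal L_{k_*}U_1=-\partial_k\mathcal L_k|_{k=k_*}U_*=2k_*U_* .
\]
By \eqref{master}, its first Fourier mode would give a regular bounded solution of $-(\M+k_*^2)f_1=2k_*f_*$. Taking the scalar product with $f_*$ gives a contradiction.
\end{proof}

\section{Nodal properties}\label{s:nodal}

For any solution, Lemma~\ref{l:basic}(ii) allows us to define smooth real functions $\tau,\theta$ by
\begin{equation}\label{tautheta}
e^{\tau+i\theta}=\frac{\nabla\sigma}{\nabla a}=1+\frac{nN\nabla c}{\nabla N},\qquad \tau=\theta=0\quad\text{on }x=0 .
\end{equation}
The function $\tau$ is even in $x$ and $y$. The function $\theta$ is odd in both, and vanishes on $y=0$ and $y=L/2$. Thus
\[
\theta=x\hat\theta,\qquad\tau=x^2\hat\tau,\qquad \hat\theta(0,y)=nc_y(0,y),
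\]
with $\hat\theta,\hat\tau$ smooth and even in $x$. As $x\to\infty$ we have $\theta\to0$ and $\tau\to\infty$, locally uniformly with respect to the solution.

Let $S=|\nabla\sigma|$ and $d=e^{-2i\theta}\nabla\sigma$. We show in Appendix~\ref{a:angle} that
\begin{align}
\Delta\theta-d\cdot\nabla\theta+S^2\bigl(1-B+2qBe^{-2\tau}\bigr)\sin\theta\cos\theta&=0,\label{theta}\\
\Delta\tau-d\cdot\nabla\tau+qBS^2(1-e^{-2\tau})\cos2\theta&=-(2q-1)BS^2\sin^2\theta .\label{tau}
\end{align}
The sign of the right-hand side of \eqref{tau} is essential in what follows.

The field $\tilde d=d-(1/x,0)$ is smooth, and its first component is odd in $x$. The functions $S^2-x^{-2}$ and $BS^2$ are smooth as well. The terms of order $x^{-2}$ therefore cancel when we pass to $\hat\theta$ and $\hat\tau$, and we obtain
\begin{align}
\Delta\hat\theta+x^{-1}\hat\theta_x-\tilde d\cdot\nabla\hat\theta+p_1\hat\theta&=0,\label{hattheta}\\
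\Delta\hat\tau+3x^{-1}\hat\tau_x-\tilde d\cdot\nabla\hat\tau+p_2\hat\tau&\le0,\label{hattau}
\end{align}
with the smooth coefficients
\[
p_1=S^2\bigl(1-B+2qBe^{-2\tau}\bigr)\frac{\sin2\theta}{2\theta}-\frac{\RE d}x,\qquad
p_2=qBS^2\frac{1-e^{-2\tau}}\tau\cos2\theta-\frac{2\RE\tilde d}x .
\]
We regard these as linear relations on $\R^2\times\R$ and $\R^4\times\R$. At the uniform string, the linear equation \eqref{hattheta} reads $\Delta\theta-(S\theta)_x+V\theta=0$, that is,
\begin{equation}\label{limit}
f_{yy}=\M f,\qquad f=x\hat\theta/W_0 .
\end{equation}

Let $\Nod$ be the set of solutions such that
\[
\hat\tau>0\ \text{ for }x\ge0,\qquad \hat\theta>0\ \text{ for }x\ge0,\ 0<y<L/2 .
\]
Let $\Nod'$ be its image under translation by $L/2$ in $y$. This translation reverses the sign condition on $\hat\theta$.

\begin{prop}\label{p:nodal}
\begin{enumerate}[(i)]
\item $\Nod$ is open in the set of solutions.
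\item Every solution with $U\ne0$ sufficiently close to $(k_*,0)$ lies in $\Nod\cup\Nod'$.
\item The closure of $\Nod$ in $\OO$ is contained in $\Nod\cup\{(k_*,0)\}$.
\end{enumerate}
\end{prop}

\begin{proof}
We first treat large $x$. Viewed as a linear equation, \eqref{theta} has drift $O(x^{-1})$ and potential $O(x^{-2})$. Hence there is $X$, locally independent of the solution, such that on $x\ge X$, $0\le y\le L/2$ we have $\tau>0$, and
\begin{equation}\label{barrier}
\psi(y)=\cos\bigl(k(y-L/4)/2\bigr)\ge1/\sqrt2
\end{equation}
is a strict supersolution. The maximum principle for $\theta/\psi$ has two consequences in this region. First, $\theta\ge0$ if this holds on $x=X$. Second, $|\theta|\le\sqrt2\max_{x=X}|\theta|$.

(i) At a point of $\Nod$, Hopf's lemma for \eqref{hattheta} gives $\hat\theta_y\ne0$ on $y=0$ and $y=L/2$. The inequalities defining $\Nod$ therefore persist on $x\le X$ for nearby solutions. They extend to $x>X$ by the preceding paragraph and the strong maximum principle.

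(ii) Let $(k_j,U_j)\to(k,0)$ be solutions with $U_j\neq0$. By Lemma~\ref{l:basic}(iii), $\hat\theta_j\not\equiv0$. Divide $\hat\theta_j$ by $\max_{x\le X}|\hat\theta_j|$. The quotients are uniformly bounded, and a subsequence converges in $C^1_{\rm loc}$ to a nonzero limit which is odd and $2\pi/k$-periodic in $y$. The corresponding $f$ is a bounded solution of \eqref{limit}. Expanding it in a sine series and using Theorem~\ref{t:linear}, we obtain
\begin{equation}\label{sine}
f=Cf_*(x)\sin k_*y,\qquad C\ne0,\qquad k_*/k\in\mathbb N .
\end{equation}
At the uniform string $\tau=-\log z$, so $\hat\tau>0$. If $k=k_*$, the argument for (i) shows that the subsequence eventually lies in $\Nod\cup\Nod'$. This proves (ii).

(iii) At a limit point of $\Nod$ we have $\hat\tau\ge0$, and $\hat\theta\ge0$ for $0<y<L/2$. Since $\tau\to\infty$, the strong maximum principle for \eqref{hattau} gives $\hat\tau>0$. Similarly, either $\hat\theta>0$ for $0<y<L/2$, or $\hat\theta\equiv0$. In the second case $U=0$, by Lemma~\ref{l:basic}(iii). The function in \eqref{sine} is then nonnegative for $0<y<\pi/k$, which forces $k=k_*$.
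\end{proof}

\section{A priori estimates}\label{s:apriori}

We now consider solutions in $\Nod$. Since $W$ is proper and has no critical points, its gradient lines start on the horizon and fill the half-cylinder. Along them, \eqref{Heq} and $\tau\ge0$ give
\[
\frac{dH}{d\sigma}=q\bigl(1-e^{-2\tau}\cos2\theta\bigr)H+n(n-1)W^2\ge2W^2 .
\]
On the line starting at $(0,y_0)$ we therefore have
\begin{equation}\label{Hlower}
R^2|\nabla W|_g^2=H\ge\kappa^2R(0,y_0)^{2n+2}+W^2 .
\end{equation}

Take $R(0,y_0)=r_+$, and let $s$ denote $g$-arclength. Then $R\le r_++s$, so $dW/ds\ge\kappa r_+^{n+1}/(r_++s)$. When $r_++s=e^{1/n}r_+$, we obtain $\kappa r_+^{n+1}/n\le W\le R^n\le er_+^n$. Thus
\begin{equation}\label{rplus}
\kappa r_+\le en .
\end{equation}

Fix $\delta>0$, and let $\Nod_\delta$ be the part of $\Nod$ where $r_-\ge\delta r_+$. In the rest of this section, the constants $C$ and those implied by $\lesssim$ and $\asymp$ depend only on $n$ and $\delta$. In particular, they do not depend on $L$.

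\subsection{Bounds for the metric}

\begin{prop}\label{p:bounds}
On $\Nod_\delta$ we have, with norms taken in the unscaled variables,
\[
\|U\|_{1/2}+\|\nabla U\|_{3/2}\lesssim1,\qquad |x\nabla\sigma|\asymp1,\qquad H\asymp(1+x)^{2n},\qquad R^n|\nabla N|\lesssim1,
\]
and $|Y-1|\lesssim1/x$ for $x\ge1$. Each derivative of $U$ is uniformly bounded when $x$ is bounded.
\end{prop}

\begin{proof}
\textbf{Size of the horizon.} In this step only, we divide $x,y,R$ by $r_+$ and $N$ by $\kappa r_+$. The equations keep their form. The surface gravity becomes $1$, the horizon radii lie in $[\delta,1]$, and $N$ tends to $N_\infty=1/(\kappa r_+)$ at infinity.

Along the gradient lines of $W$, Lemma~\ref{l:basic}(i) and \eqref{Hlower} give $|dc/dW|\le H^{-1/2}\le\delta^{-n-1}$. Lemma~\ref{l:basic}(i) also gives $H^{1/2}\le R^{n+1}+nW$. Hence
\begin{equation}\label{collar}
R\asymp1,\qquad H\asymp1\qquad\text{on }\{W\le1\}.
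\end{equation}
Let $R_1$ be the maximum of $R$ on this set. On $\{W=1\}$ we have $a=-nc\ge-C$. Since $a$ is $g$-harmonic and $R^{1-n}$ is $g$-superharmonic,
\begin{equation}\label{adecay}
0<\log N_\infty-a\le(\log N_\infty+C)(R_1/R)^{n-1}\qquad\text{on }\{W\ge1\}.
\end{equation}

Follow a gradient line of $W$ from the horizon. By \eqref{collar}, it reaches $W=1$ at arclength $s\lesssim1$. As long as $R\le2R_1$, we have $dW/ds\ge W/(2R_1)$ by \eqref{Hlower}, whereas $W\le s(2R_1)^n$ because $N\le s$. The line therefore reaches $R=2R_1$ at some $s\lesssim1$. There $a\le C$, and \eqref{adecay} yields
\[
\log N_\infty-C\le\tfrac12(\log N_\infty+C).
\]
So $N_\infty\lesssim1$. Together with \eqref{rplus}, this gives $r_\pm\asymp1$ in the original normalization, to which we now return. The same arguments give \eqref{collar} and \eqref{adecay} there, with $N_\infty=1$.

\textbf{Decay in terms of $W$.} On $\{W\ge1\}$ we have $R\ge\rho\ge1$. By \eqref{adecay}, it follows that $|a|\lesssim\rho^{1-n}$ and $R\asymp\rho$. The $g$-distance $D$ to the horizon satisfies $R\le r_++D$ and $1\le W\le\kappa D(r_++D)^n$, so $D\gtrsim R$. Theorem~\ref{t:tools}(i), applied to $-a$, gives $|\nabla a|_g\lesssim\rho^{-n}$. Since $|\nabla\sigma|_g\ge1/R$ by \eqref{Hlower}, we obtain $e^{-\tau}\lesssim\rho^{1-n}$.

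By \eqref{Yeq}, the function $\mu=\rho^{n-1}(Y-1)$ satisfies
\[
|d\mu/d\sigma|\le qe^{-2\tau}\bigl(|\mu|+\rho^{n-1}\bigr)\lesssim\rho^{1-n}(|\mu|+1)
\]
along the gradient lines. It is bounded on $\{W=1\}$, and hence on $\{W\ge1\}$ by Gronwall's inequality. Also $Y\ge n^{-2}$, by \eqref{Hlower}. Consequently $B_-(W)\le B\le B_+(W)$, where
\[
B_\pm(W)=\pm CW^2\quad(W\le1),\qquad B_\pm(W)=\frac{n-1}n\pm C\rho^{-1/2}\quad(W>1).
\]

\textbf{Comparison of $W$ with $x$.} Define increasing $C^{1,1}$ functions $\Phi_\pm(W)$ by
\[
W\Phi_\pm''+B_\pm\Phi_\pm'=0,\qquad\Phi_\pm(0)=0,\qquad\lim_{W\to\infty}d\Phi_\pm/d\rho=1 .
\]
Then $\Phi_\pm\asymp W$ for $W\le1$. For $W\ge1$ we have $\Phi_\pm\asymp\rho$ and $\Phi_\pm=\rho+O(\rho^{1/2})$. The second equation in \eqref{system} is $W\Delta W=B|\nabla W|^2$, so
\[
\Delta\bigl(\Phi_\pm(W)\bigr)=(B-B_\pm)\Phi_\pm'|\nabla W|^2/W .
\]
Thus $\Phi_+(W)$ is superharmonic and $\Phi_-(W)$ is subharmonic. Both vanish at $x=0$ and are asymptotic to $x$. The maximum principle on the half-cylinder gives $\Phi_-(W)\le x\le\Phi_+(W)$. Hence
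\begin{equation}\label{Wx}
W\asymp x(1+x)^{n-1},\qquad |\rho-x|\lesssim x^{1/2}\quad\text{for }x\ge1 .
\end{equation}
This proves the bounds for $H$ and $Y$, and it gives $|U|\lesssim(1+x)^{-1/2}$.

\textbf{Derivatives for large $x$.} We work on discs of radius $x/2$ in the half-plane. Theorem~\ref{t:tools}(ii), applied to the rescaled equation for $\rho$ in \eqref{Yeq}, gives $|\nabla\rho|\lesssim1$. Then $|\Delta\rho|\lesssim x^{-2}$. Linear interior estimates for $\rho-x$ and for $a$ now give
\[
|\nabla(\rho-x)|\lesssim x^{-1/2},\qquad|\nabla a|\lesssim x^{-n},
\]
with the corresponding H\"older bounds. All the asserted estimates follow for large $x$.

\textbf{Derivatives for bounded $x$.} Here constants may also depend on the range of $x$. The odd extension of $W$ satisfies $\Delta W=n(n-1)W|\nabla W|^2/H$. Theorem~\ref{t:tools}(ii) gives $|\nabla W|\lesssim1$, and hence $e^b\lesssim1$. The functions $w=W/x\asymp1$ and $c$ are bounded and solve
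\[
\Delta w+\frac2xw_x=n(n-1)\frac{w|\nabla W|^2}H,\qquad
\Delta c+\frac1xc_x+\frac{\nabla w}w\cdot\nabla c=(n-1)\frac{e^{2b}}{R^2}.
\]
Interior $W^{2,p}$ estimates in $\R^3\times\R$ and $\R^2\times\R$ bound first $w$ and then $c$ in $C^{1,1/2}$. This bounds $U$ in $C^{1,1/2}$.

Finally, consider a disc of fixed radius centered on $x=0$. By Theorem~\ref{t:tools}(iii), $|\nabla W|\asymp|\varphi|$ there, for a bounded holomorphic function $\varphi$ without zeros. At the center, $|\nabla W|=w\asymp1$. Harnack's inequality for $\log(C/|\varphi|)$ gives $|\nabla W|\gtrsim1$ on the disc of half the radius. Thus $|x\nabla\sigma|\asymp1$. Higher derivatives are bounded by the iteration in Section~\ref{s:fixed}.
\end{proof}

\subsection{Bounds for the period}

\begin{prop}\label{p:period}
On $\Nod_\delta$ we have $L\asymp1$.
\end{prop}

\begin{proof}
The coefficients $\tilde d$ and $p_1$ in \eqref{hattheta} are uniformly bounded. For small $x$ this follows from Proposition~\ref{p:bounds}, which gives $N_x\gtrsim1$ and bounds for all derivatives. Elsewhere it follows from $|d|=S\lesssim1/x$, $B\lesssim1$ and $\tau\ge0$.

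If $L$ is small, the function \eqref{barrier} is therefore a strict supersolution of \eqref{hattheta} on all of $\R^2\times[0,L/2]$. Since $\hat\theta$ vanishes on the boundary and at infinity, it vanishes identically. This is impossible in $\Nod$, so $L\gtrsim1$.

Suppose that $L_j\to\infty$ along a sequence in $\Nod_\delta$. Since $c_j(0,\cdot)$ is uniformly bounded, there are points $y_j\in[L_j/8,3L_j/8]$ with
\[
\hat\theta_j(0,y_j)=n\,\partial_yc_j(0,y_j)\to0 .
\]
Translate $y_j$ to $0$. By Harnack's inequality, $\hat\theta_j\to0$ locally uniformly, and a subsequence of $\hat\theta_j/\hat\theta_j(0,0)$ converges in $C^1_{\rm loc}$ to a positive function on $\R^2\times\R$.

By Proposition~\ref{p:bounds}, a further subsequence of the solutions converges in $C^\infty_{\rm loc}$ to a solution on the half-plane with the same bounds. It satisfies $\nabla N\wedge\nabla R\equiv0$. By the remark after Lemma~\ref{l:basic}, it is the uniform string.

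We have thus obtained a positive solution $f$ of \eqref{limit} on $[0,\infty)\times\R$, regular at $x=0$. For every smooth compactly supported $\phi$,
\[
\iint\bigl(|\nabla\phi|^2-V\phi^2\bigr)W_0\,dx\,dy=\iint f^2|\nabla(\phi/f)|^2W_0\,dx\,dy\ge0 .
\]
By approximation, the left-hand side is also nonnegative for $\phi=f_*(x)\eta(y)$ with $\eta\in C_c^\infty(\R)$. This gives $\int\eta'^2\ge k_*^2\int\eta^2$ for all such $\eta$, which is false.
\end{proof}

\section{Dimension-breaking bifurcation}\label{s:bif}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{l:map} and Theorem~\ref{t:linear}, Theorem~\ref{t:bif} applies to $\K$ at $k_*$. Let $\mathcal S$ be the closure in $\OO$ of the set of solutions with $U\ne0$, and let $\mathcal C_0$ be its component through $(k_*,0)$.

Near this point, $\mathcal S$ is a smooth curve tangent to $U_*$. The variation of $R(0,y)$ in the direction $U_*$ is $n^{-1}f_*(0)\cos k_*y\not\equiv0$. We may therefore parametrize the curve by $\eps$, where $-\eps$ is the first cosine coefficient of $R(0,\cdot)$. Translation by $L/2$ maps the curve to itself and reverses $\eps$. Hence $k$ is even in $\eps$, and the expansions in (i) follow.

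By Proposition~\ref{p:nodal}, the set $\Nod\cup\Nod'\cup\{(k_*,0)\}$ is open and closed in $\mathcal S$, so it contains $\mathcal C_0$. In particular, $\mathcal C_0$ contains no other point with $U=0$. By Theorem~\ref{t:bif}, it is not compact. Set
\[
\mathcal C=(\mathcal C_0\cap\Nod)\cup\{(k_*,0)\}.
\]
This set is closed in $\OO$. The component $\mathcal C_0$ is the union of $\mathcal C$ and its translate, and these two closed sets meet only at $(k_*,0)$. Hence $\mathcal C$ is connected and not compact. Its elements are black strings by Lemma~\ref{l:basic}. The identity $\hat\theta(0,y)=nc_y(0,y)$ gives (ii). It also shows that $\mathcal C$ contains exactly the half $\eps\ge0$ of the local curve, which completes (i).

By Propositions~\ref{p:bounds} and~\ref{p:period}, the set $\Nod_\delta$ is contained in some $\OO_j$. The solutions in $\OO_j$ form a compact set, so (iii) holds. Since $\mathcal C$ is not compact, $r_-/r_+$ has infimum $0$ on $\mathcal C$. This ratio is continuous and equals $1$ at $(k_*,0)$, so it takes every value in $(0,1)$. Together with \eqref{rplus}, this proves (iv).
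\end{proof}

\appendix
\section{General results}\label{a:tools}

The first theorem combines those of Crandall and Rabinowitz \cite{CR} and Rabinowitz \cite{Rab}. See \cite[Chapters I and II]{Kiel} for nonlinear dependence on the parameter.

\begin{thm}\label{t:bif}
Let $\mathcal B$ be a Banach space, and let $\OO\subset(0,\infty)\times\mathcal B$ be an open set containing $(0,\infty)\times\{0\}$. Let $\K:\OO\to\mathcal B$ be smooth, and compact on a neighborhood of each point, with $\K(k,0)=0$. Assume that the kernel of $I-d_U\K(k_*,0)$ is spanned by $U_*\neq0$, and that $\partial_kd_U\K(k_*,0)U_*$ is not in its range. Let $\mathcal S$ be the closure in $\OO$ of the set of fixed points with $U\ne0$.

Then near $(k_*,0)$ the set $\mathcal S$ is a smooth curve $(k(\eps),\eps U_*+O(\eps^2))$. Its component through $(k_*,0)$ is either noncompact or contains a point $(k,0)$ with $k\ne k_*$.
\end{thm}

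Besides standard linear elliptic theory \cite{GT}, we use the following estimates.

\begin{thm}\label{t:tools}
\begin{enumerate}[(i)]
\item (Cheng--Yau \cite{CY}) Let $f$ be positive and harmonic on a ball of radius $D$ in a complete manifold with $\Ric\ge0$. Then $|\nabla f|_g\le Cf/D$ at the center, where $C$ depends only on the dimension.
\item (Ladyzhenskaya--Ural'tseva \cite[Chapter 4]{LU}) If a smooth real function satisfies $|f|\le M$ and $|\Delta f|\le M|\nabla f|^2$ on the unit disc, then $|\nabla f(0)|\le C(M)$.
\item (Similarity principle \cite[Chapter III]{Vekua}) If a smooth real function satisfies $|\Delta f|\le M|\nabla f|$ on the unit disc, then $f_x-if_y=e^h\varphi$, with $\varphi$ holomorphic, $h$ continuous and $|h|\le C(M)$.
\end{enumerate}
\end{thm}

\section{Mapping properties of $T_k$ and $G$}\label{a:map}

We prove Lemma~\ref{l:map}.

\paragraph{The operator $T_k$.} For even $f$ we have $f_x/x=\int_0^1f_{xx}(sx,y)\,ds$, so $T_k$ is bounded. It is triangular, with diagonal entries $p^{-1}\operatorname{div}(p\nabla\,\cdot\,)$ for $p=W_0$ and $p=x^2$. These are injective on $\Z$ by the maximum principle. To solve $\operatorname{div}(p\nabla f)=ph$ with $h\in\Y$, we split $h$ into its mean in $y$ and a part with mean zero.

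If $h$ depends only on $x$, take $f'=p^{-1}\int_0^xph$ and $f(\infty)=0$. At infinity $p$ is comparable to $x^n$ or $x^2$, so $f'=O(x^{-3/2})$ and $f\in\Z$.

On functions with mean zero, $\iint p|\nabla f|^2\ge k^2\iint pf^2$. The Dirichlet form is thus coercive, and it remains so after conjugation by $e^{k|x-m|/2}$. For data supported in $|x-m|\le1$, the Lax--Milgram lemma and local Schauder estimates give a solution which decays exponentially in $|x-m|$. The bound is uniform in $m$, because $p$ varies polynomially. Summing over a partition of unity, we find that $f$ and its first two derivatives have finite norm $\|\cdot\|_{5/2}$.

\paragraph{The map $G$.} For bounded $x$, the coefficients of the linear equation defining $H$ depend smoothly on $(k,U)$ in $C^{1/2}$, as long as $x\nabla\sigma\ne0$. By variation of constants, so does $H$. The second component of $G$ is
\[
2\Bigl(\frac1x-\sigma_0'\Bigr)\nu_x-|\nabla\nu|^2+n(n-1)\frac{|\nabla W|^2}H-B_0\sigma_0'^2,
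\]
in which no term is singular at $x=0$.

For $x\ge1$, all the following bounds hold in the local $C^{1/2}$ norms. We have $\nabla a=O(x^{-5/4})$, so $E=O(x^{-3/2})$. The function $\mu=\rho^{n-1}(Y-1)$ solves
\[
\mu_x+q(\RE E)\mu=-q(\RE E)\rho^{n-1}.
\]
The coefficient $\RE E$ is integrable, so variation of constants gives $\mu=O(x^{n-3/2})$. Thus $Y-1=O(x^{-1/2})$, with smooth dependence on $(k,U)$ in this weighted norm. In particular, $\OO$ is open.

With $\tilde B=B-(n-1)/n=O(x^{-1/2})$, the second component of $G$ equals
\[
2\Bigl(\frac1x-\frac{\sigma_0'}n\Bigr)\nu_x-\frac{|\nabla\nu|^2}n+\tilde B|\nabla\sigma|^2-\tilde B_0\sigma_0'^2 .
\]
Since $\sigma_0'=n/x+O(x^{-3/2})$, every term is $O(x^{-5/2})$. So is $\nabla u\cdot\nabla\nu$. The operations involved are products, exponentials, reciprocals and integrals in $x$. They are smooth in these norms and bounded on each $\OO_j$. \qed

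\section{Computation of the equations for $\tau$ and $\theta$}\label{a:angle}

Apply $\partial_x-i\partial_y$ to the logarithm of \eqref{tautheta}, use \eqref{system}, and take complex conjugates. This gives
\begin{equation}\label{CR}
\nabla\tau-i\nabla\theta=(B-1)\nabla\sigma+e^\tau\cos\theta\,\nabla a .
\end{equation}
Let the subscripts $1$ and $2$ denote derivatives along $e_1=\nabla a/|\nabla a|$ and $e_2=ie_1$. Then $\nabla\sigma=Se^{i\theta}e_1$ and $d\cdot\nabla f=S(f_1\cos\theta-f_2\sin\theta)$. The $e_2$-component of \eqref{CR} is
\begin{equation}\label{CR2}
\tau_2-\theta_1=(B-1)S\sin\theta .
\end{equation}
Now apply $\partial_x-i\partial_y$ to \eqref{CR}. Using \eqref{system}, \eqref{Beq} and $E=e^{-2\tau-2i\theta}\nabla\sigma$, we obtain
\[
\begin{split}
\Delta\tau-i\Delta\theta={}&BS^2\bigl(2-q-B+qe^{-2\tau+2i\theta}\bigr)+(B-1)^2S^2-S^2\cos^2\theta\\
&+S\bigl((\tau_1-i\tau_2)\cos\theta-(\theta_1-i\theta_2)\sin\theta\bigr).
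\end{split}
\]
Eliminating $\tau_2$ from the imaginary part by \eqref{CR2} gives \eqref{theta}. Eliminating $\theta_1$ from the real part gives
\[
\Delta\tau-d\cdot\nabla\tau=BS^2\bigl(q(e^{-2\tau}\cos2\theta-1)+\sin^2\theta\bigr),
\]
which is \eqref{tau}, because $1-\cos2\theta=2\sin^2\theta$.

\end{document}
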